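\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,url}
\newcommand\R{\mathbf R}\newcommand\Z{\mathbf Z}\newcommand\Q{\mathbf Q}
\newcommand\T{\mathbf T}\renewcommand\P{\mathbf P}\newcommand\E{\mathbf E}
\newcommand\ep{\varepsilon}\newcommand\ord{\operatorname{ord}}
\newcommand\nc{\operatorname{nc}}\newcommand\la{\langle}\newcommand\ra{\rangle}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Singularity of random symmetric matrices]{Integral lattices and the singularity of random symmetric matrices, up to a polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_n$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent uniform signs. We prove that $M_n$ is singular with probability at most $n^C2^{-n}$ for an absolute constant $C$. The best previous bound was $2^{-n+o(n)}$, and equal or opposite rows give the lower bound $(1-o(1))n^22^{-n}$. The proof groups singular matrices by an integral lattice and shows that a large group would produce too many nearly singular matrices.
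\end{abstract}

\maketitle

\section{Introduction}

Write $p_n$ for the probability that an $n\times n$ matrix of independent uniform signs is singular. Koml\'os \cite{K} proved that $p_n\to0$. Kahn, Koml\'os and Szemer\'edi \cite{KKS} obtained an exponential bound, whose base was lowered in \cite{TV,BVW}. Tikhomirov \cite{Tik} showed that $p_n=(1/2+o(1))^n$, and a recent preprint of Hu, Song and Wu \cite{HSW} gives $p_n=(2+o(1))n^22^{-n}$.

Now let $M_n$ be symmetric, with independent uniform signs on and above the diagonal, and let $q_n=\P(\det M_n=0)$. Two given rows are equal with probability $2^{-n}$, and opposite with the same probability. Inclusion-exclusion gives
$$q_n\ge(1-o(1))n^22^{-n}.$$

Costello, Tao and Vu \cite{CTV} proved that $q_n\to0$. Nguyen \cite{Ng} showed that $q_n=O(n^{-C})$ for every $C$, and Vershynin \cite{Ver} that $q_n\le\exp(-n^c)$. After further progress, including \cite{FJ,CMMM}, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS1} reached $q_n\le e^{-cn}$. The record is in a preprint of OpenAI \cite{OA1}, which determines the exponential rate:
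$$q_n=2^{-n+o(n)}.$$
Its companion \cite{OA2} finds the rate for biased signs. We replace the subexponential factor by a polynomial.

\begin{theorem}[Main theorem]\label{main}
There is an absolute constant $C$ such that, for all $n\ge2$,
$$q_n\le n^C2^{-n}.$$
\end{theorem}

Thus $q_n=n^{\Theta(1)}2^{-n}$. The exponent given by our proof is much larger than $2$, and we have not been able to prove the following expected asymptotic.

\begin{conjecture}\label{conj}
$q_n=(1+o(1))n^22^{-n}$.
\end{conjecture}

{\bf Notation.} Throughout, $N=n-1$ is large, and $C,c$ are positive constants which may change from line to line. A \emph{bit matrix} is a symmetric matrix with entries in $\{0,1\}$, and random ones are uniform. Their order $m$ lies in $[N-\sqrt N,N]$ unless we say otherwise. A property holds \emph{typically} if it fails with probability $O(e^{-cN})$, and \emph{overwhelmingly} if it fails with probability $O(4^{-N})$. For a property of nonsingular matrices, only nonsingular matrices count as failures.

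We write $M^J$ for $M$ with the rows and columns in $J$ deleted, and $b_j$ for the $j$-th column, restricted to the rows under discussion. For $\theta\in\T^m=\R^m/\Z^m$, $|\theta|$ is the Euclidean distance to $\Z^m$. We put $\Theta_B=\{\theta\in\T^m:B\theta=0\}$. For an abelian group $G$, $G[k]$ is its $k$-torsion and $\exp G$ its exponent; $\ord_p$ is the $p$-adic valuation. For a sublattice $K\subset\Z^m$ of finite index, $\rho(K)$ is the largest probability that a uniform vector of $\{0,1\}^m$ lies in a given coset of $K$.

\section{The approach}

Multiplying $M_n$ by its corner entry and conjugating by a diagonal sign matrix brings it to the form
\begin{equation}\label{bits}
\begin{pmatrix}1&\mathbf 1^T\\ \mathbf 1&\mathbf 1\mathbf 1^T-2M\end{pmatrix},
\end{equation}
where $M$ is a random bit matrix of order $N$. The Schur complement is $-2M$, so $q_n=\P(\det M=0)$. In Section \ref{s3} we reduce Theorem \ref{main} to the following.

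\begin{theorem}\label{corank1}
$\P(\operatorname{rank}M=N-1)\le N^C2^{-N}$.
\end{theorem}

Equivalently, such matrices are at most polynomially more numerous than bit matrices of order $N-1$. Each is the Gram matrix of $N$ vectors in an integral lattice of rank $N-1$. We keep $N-3$ of the vectors, the \emph{core}, and project the other three to the plane orthogonal to the core. Ignoring polynomial factors, the argument has three steps.

\begin{enumerate}
\item Suppose that the singular matrices with a given core and lattice use $L$ further vectors in all. There are at most $L^3$ such matrices. By the pigeonhole principle, about $L$ pairs of these vectors make an angle $O(1/L)$ in the plane.
\item The Gram matrix of the core and such a pair has order $N-1$. It is a bit matrix, apart from one symmetric pair of integer entries. Its last Schur complement is proportional to the \emph{square} of the angle, and only a proportion $L^{-2}$ of such matrices are so close to singular. This bounds the sum of $L^3$ over all cores and lattices.
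\item Step 2 requires that a matrix of order $N-1$ arise, on average, from only polynomially many lattices. Proving this takes most of the paper.
\end{enumerate}

An \emph{integral lattice} $\Lambda$ is a free abelian group with a nondegenerate, possibly indefinite, integer-valued symmetric bilinear form. The group $G(\Lambda)=\Lambda^*/\Lambda$ carries a nondegenerate pairing to $\Q/\Z$. A nonsingular symmetric integer matrix $B$ is the Gram matrix of an integral lattice $\Lambda_B$, and
$$G_B:=G(\Lambda_B)=\Z^m/B\Z^m\cong\Theta_B.$$
If $M$ has rank $N-1$ and primitive kernel vector $v$, we put $\Lambda_M=\Z^N/\Z v$, with the form given by $M$.

\begin{definition}\label{adm}
An integral lattice $\Lambda$ is \emph{reduced} if, for each prime $p$, the two largest invariant factors of the $p$-part of $G(\Lambda)$ have ratio $1$ or $p$. Missing factors count as $1$.

Let $B$ be nonsingular of order $m$, and let $\Lambda\supset\Lambda_B$ be integral of rank $m+1$. Put $\Lambda'=\Lambda\cap\Q\Lambda_B$ and $I=\Lambda'/\Lambda_B\subset G_B$. Let $d$ be the index of the image of $(\exp G(\Lambda))\Lambda^*$ in $\Lambda/\Lambda'\cong\Z$. We call $\Lambda$ \emph{admissible for $B$} if it is reduced, $I$ is generated by two elements, and $h=|I|d$ satisfies
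$$h\le e^{N^{0.998}},\qquad |G_B[h]|\le e^{N^{0.998}}.$$
\end{definition}

\begin{theorem}[Three good rows]\label{good}
Outside an event of probability $N^C2^{-N}$, if $M$ has rank $N-1$ then there are an integral lattice $\Lambda\supset\Lambda_M$ of the same rank and a set $J$ of three indices with the following properties.
\begin{itemize}
\item $M^J$ is nonsingular, and $|(M^J)^{-1}b_z|\le N^C$ for $z\in J$.
\item For $z\in J$, $A=M^{\{z\}}$ is nonsingular and $|A^{-1}b_z|\le N^{20}$.
\item For each pair $\{y,z\}\subset J$, $B=M^{\{y,z\}}$ is nonsingular and $\Lambda$ is admissible for $B$.
\end{itemize}
\end{theorem}

Fix a constant $C_1$, and let $B$ be a nonsingular bit matrix of order $m=N-2$. A \emph{column} is a vector $x\in\{0,1\}^{m-1}\times\{t\}$, where $t$ is an integer with $|t|\le N^{C_1}$. For a column $x$ and a bit $a$, put
\begin{equation}\label{AQ}
A=\begin{pmatrix}B&x\\x^T&a\end{pmatrix},\qquad Q=a-x^TB^{-1}x.
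\end{equation}
If $Q\ne0$, let $\mathcal L(B,x,a)$ be the set of lattices in $\Q\Lambda_A$ which contain $\Lambda_A$ and are admissible for $B$. It is empty if $Q=0$. For a subgroup $I\subset G_B$, let $n_I$ be the number of columns $x$ whose class lies in $I$ and which satisfy $|B^{-1}x|\le N^{C_1}$. Put
$$\mu(B,x,a)=\sum_{\Lambda\in\mathcal L(B,x,a)}n_{I(\Lambda)}.$$

\begin{theorem}[Few lattices]\label{few}
Fix $\ep>0$.
\begin{enumerate}
\item Overwhelmingly, there is a set $X_B$ containing at most $2^{0.05m}$ columns for each $t$, such that $|\mathcal L(B,x,a)|\le e^{\ep N}$ for $x\notin X_B$, and $|\mathcal L(B,x,a)|\le2^{0.6m}$ for all $x$.
\item Typically, with a constant $c$ independent of $\ep$, there are cosets $\mathcal C_i$ of lattices $K_i\supset B\Z^m$ and weights $w_i\ge0$ such that $\sum w_i\le e^{\ep N}$ and
$$\mu(B,x,a)\le\sum_iw_i1_{\mathcal C_i}(x)+2^{0.65m}1_{X_B}(x).$$
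The quantity $\Sigma(B)=\sum w_i\rho(K_i)$, set equal to $0$ for atypical $B$, has expectation at most $N^C$.
\end{enumerate}
\end{theorem}

The reduction \eqref{bits}, the use of the pairing on $G_B$, and the use of the reverse Minkowski theorem in this problem come from \cite{OA1}. We do not use the main theorem of that preprint, but we do quote its deterministic covering theorem (Theorem \ref{cover}). Section \ref{s5} follows the strategy of a lattice intersection theorem proved for biased entries in \cite{OA2}. Section \ref{s4} adapts the replacement idea of \cite{KKS} and the level set argument of Hal\'asz \cite{Hal}. The small ball estimate in Step 2 rests on \cite{CJMS2}. To our knowledge, the pigeonhole argument of Steps 1 and 2 is new.

Section \ref{s3} treats sparse vectors. Sections \ref{s4} and \ref{s5} bound $\rho(K)$ for all lattices $K$ containing the columns of a random bit matrix. Theorems \ref{good}, \ref{few} and \ref{corank1} are proved in Sections \ref{s6}, \ref{s7} and \ref{s8}.

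\section{Sparse vectors and a rank reduction}\label{s3}

We use the Erd\H os--Littlewood--Offord inequality, Odlyzko's bound for subspaces, and Kneser's theorem in their standard forms \cite{TVbook}.

\begin{lemma}\label{rank}
Overwhelmingly, every principal submatrix of a bit matrix has corank at most $N^{0.6}$ over $\Q$ and modulo every prime $p\le N^N$, and has at most $N^{0.6}$ singular values below $N^{-5}$.
\end{lemma}

\begin{proof}
Fix the submatrix $B$, the field, and $k=\lceil N^{0.6}\rceil$. A $k$-dimensional subspace of the kernel has a basis matrix $U$ whose rows in some $k$-set $J$ form the identity. Suppose that $B'$ agrees with $B$ outside $J\times J$ and has such a matrix $U'$ for the same $J$. The $J\times J$ block of $B-B'$ equals $U'^TBU-(B'U')^TU=0$. So the block is determined by $J$ and the other entries, and the probability is at most $2^{N-k^2/2}$.

For small singular values choose $J$ to maximize the minor, so that $U$ has entries at most $1$ in absolute value. The entries of the same block are then smaller than $1$, hence zero. A union bound finishes the proof.
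\end{proof}

All minors of a bit matrix are at most $N^N$. So we may assume that $G_B$ and $G(\Lambda_M)$ are generated by $N^{0.6}$ elements.

\begin{lemma}\label{sparse}
There is $c_0>0$ such that a bit matrix of order $m$ has a nonzero kernel vector with support at most $c_0m$, over $\Q$ or modulo some odd prime, with probability at most $m^C2^{-m}$. If the prime $2$ is included, the probability is at most $2^{-m/2}$.
\end{lemma}

\begin{proof}
Take a minimal support, of size $s$, preferring a rational dependence if there is one. Some $s-1$ rows determine the vector up to scaling. In the modular case, some $s$ rows also give a nonzero integer minor divisible by $p$, which leaves at most $s^2$ primes. At least $m-3s$ other rows lie outside the support and are independent on it. Each is orthogonal to the vector with probability at most $1/2$.

This improves to $3/8$ if $s\ge3$ and the characteristic is not $2$. Indeed, four solutions in $\{0,1\}^3$ would form a parity class, which forces twice a coefficient to vanish. Now sum over $s$ and over the at most $\binom ms^3$ choices of sets.
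\end{proof}

\begin{proof}(of Theorem \ref{main}, assuming Theorem \ref{corank1})
Let $P_j(k)$ be the probability that a bit matrix of order $j\le N$ has corank $k$ and no nonzero kernel vector with support at most $c_0N$. Let $k\ge2$. The kernel is nonzero at $c_0N$ or more coordinates. Deleting any one of them leaves corank $k-1$ and no sparse kernel vector, and the deleted column is orthogonal to the new kernel. By the Erd\H os--Littlewood--Offord inequality,
$$P_j(k)\le CN^{-1/2}P_{j-1}(k-1).$$
Hence $P_N(k)\le(CN^{-1/2})^{k-1}N^C2^{-(N-k+1)}$ for $k\le N^{0.6}$. Sum over $k$, and use Lemmas \ref{rank} and \ref{sparse} for the remaining matrices.
\end{proof}

The next lemma is a crude form of no-gaps delocalization \cite{RV}.

\begin{lemma}\label{gaps}
Fix $\ep>0$. Outside an event of probability $N^C2^{-N}$, every unit vector $u$ such that $Mu$ has at most three nonzero coordinates has fewer than $\ep N$ coordinates with $|u_j|\le N^{-20}$.
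\end{lemma}

\begin{proof}
Fix the three exceptional rows. Suppose first that fewer than $N^{0.1}$ coordinates exceed $N^{-10}$. Round these to precision $N^{-10}$ and replace the others by zero. Rows outside the support then have inner product $O(N^{-9})$ with the rounded vector. If three coordinates exceed $N^{-6}$, each row does so with probability at most $3/8$, and there are $e^{o(N)}$ rounded vectors. Otherwise we keep only the two largest coordinates. There are $N^C$ rounded vectors, and each row has inner product $O(N^{-5})$ with probability at most $1/2$. The total is at most $N^C2^{-N}$.

Now suppose that $N^{0.1}$ coordinates exceed $N^{-10}$, and that $|u_j|\le N^{-20}$ on a set $Z$ of size $\lceil\ep N\rceil$. Condition on $M^Z$. By Lemma \ref{rank}, $u$ lies within $2N^{-13}$ of a known subspace of dimension at most $N^{0.6}+3$. Its unit ball has an $N^{-13}$-net of size $e^{o(N)}$. The rows in $Z$ are independent outside $Z$, and each has inner product $O(N^{-12})$ with a relevant net point with probability $O(N^{-0.05})$. This beats the $2^N$ choices of $Z$ by a superexponential factor.
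\end{proof}

\section{The inverse Littlewood--Offord problem for lattices of moderate index}\label{s4}

Put $\sigma(\theta)=\sum_i\sin^2\pi\theta_i$, and note that $\sqrt\sigma$ is subadditive on $\T^m$. Let $\chi:\Z^m\to H$ be a surjection onto a finite group, with kernel $K$. For $\theta$ uniform in $K^*/\Z^m$, define
$$f(\lambda)=-\log\E\,e^{-\lambda\sigma(\theta)}.$$
This function is increasing and concave.

Let $\rho_J\ge\rho(K)$ be the largest atom of $\chi(x)$ for a uniform bit vector $x$ supported on $J$. Fourier inversion gives $\rho_J\le\E\prod_{i\in J}|\cos\pi\theta_i|$. Use $|\cos|\le1-\frac12\sin^2$ and the inequalities of Maclaurin and Jensen. For a uniform set $J$ of size $j$ we get
\begin{equation}\label{jensen}
\E_J\log(1/\rho_J)\ge f(j/2m).
\end{equation}
In particular $\rho(K)\le e^{-f(1/2)}$. If we expose the columns of $B$ in a random order, their new entries occupy uniform sets of sizes $m,m-1,\dots,1$. Therefore, for fixed $\chi$,
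\begin{equation}\label{fixed}
\P(\chi(b_j)=0\text{ for all }j)\le\exp\Big(-\sum_{j\le m}f(j/2m)\Big).
\end{equation}

\begin{lemma}[Replacement]\label{swap}
Let $1<|H|\le N^N$, $\zeta\in H^m$, $y\ge\log N$ and $0<\nu\le1/8$. Suppose that $r=\lceil24y/\nu\rceil<m$. Let $\kappa=r\log|H|$; if $H$ is cyclic we may instead take $\kappa=N\log N$. The probability that some surjection $\chi:\Z^m\to H$ satisfies
$$\chi(b_j)=\zeta_j\text{ for all }j,\qquad\rho(K)\ge e^{-y},\qquad f(1/4)-f(\nu)\ge\delta$$
is at most $\exp(-\delta m/2+2m+3\nu my+ry+\kappa)$.
\end{lemma}

\begin{proof}
Take independent vectors $Y_1,\dots,Y_{m-r}$, independent of $B$. Their entries are independent, equal to $1$ and $-1$ with probability $\nu/8$ each, and zero otherwise. Expose the columns of $B$ in a random order.

For each set $U$ of at most $r$ steps we play the following game. We hold a primitive sublattice $L\subset\Z^m$ and a homomorphism $\psi:L\to H$. Initially $L$ is the saturation of the span of the $Y_i$, $\psi=0$, and our capital is $1$.
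\begin{itemize}
\item At a step in $U$, replace $L$ by the saturation of $L+\Z b_j$. Extend $\psi$ uniformly at random subject to $\psi(b_j)=\zeta_j$. We lose our capital if $b_j$ was already in $L$, or if there is no extension.
\item At any other step, multiply the capital by the indicator of the event $\{b_j\in L,\ \psi(b_j)=\zeta_j\}$, divided by its conditional probability.
\end{itemize}
The expected final capital, summed over $U$, is at most $2^m$.

Now fix $B$ for which such a $\chi$ exists. Since $1-\frac\nu2\sin^2\ge e^{-\nu\sin^2}$, we have $\P(Y_i\in K)\ge e^{-f(\nu)}\ge e^{-y}$. Over any field, $Y_i$ lies in a given subspace of codimension $r$ with probability at most $(1-\nu/4)^r\le e^{-y}N^{-5}$. So, with probability at least $\frac12e^{-mf(\nu)}$, the $Y_i$ lie in $K$ and are independent modulo every prime dividing $|H|$. In that case $\chi$ vanishes on the initial $L$.

Let $U$ be the set of steps at which the span grows. At such a step there are $|H[a]|$ extensions, where $a$ is the index of $L+\Z b_j$ in its saturation. The product of these indices is at most $m^{m/2}$, by Hadamard's inequality. Hence all the extensions agree with $\chi$ with probability at least $e^{-\kappa}$. The final capital is then at least $e^{-ry}\prod_J\rho_J^{-1}$, where $J$ runs over the $m$ sets of new entries. By \eqref{jensen} and Jensen's inequality, its mean over the order is at least $\exp(-ry+\sum_jf(j/2m))$. Finally,
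$$\sum_{j\le m}f(j/2m)-mf(\nu)\ge\delta m/2-3\nu my.$$
The lemma follows from Markov's inequality.
\end{proof}

\begin{lemma}\label{code}
Fix $1<q\le e^{N^{0.01}}$ and $\zeta\in\T^m$. With probability $1-e^{-cN\log N}$, there is no $\theta$ of order $q$ such that $B\theta=\zeta$, $\sigma(\theta)\le N^{0.9}$, and every nonzero multiple of $\theta$ has at least $N^{0.99}$ nonzero coordinates.
\end{lemma}

\begin{proof}
Let $T_t=\{\phi\in\Z\theta:\sigma(\phi)\le t\}$, so that $T_t+T_t\subset T_{4t}$. On a nontrivial subgroup of $\Z\theta$, the mean of $\sigma$ is at least $N^{0.99}/2$. So for $t<N^{0.99}/8$ the stabilizer of $T_t+T_t$ is trivial, and Kneser's theorem gives $|T_{4t}|-1\ge2(|T_t|-1)$.

Integrating, we find that $F(\lambda)=\sum_{\phi\ne0}e^{-\lambda\sigma(\phi)}$ satisfies
$$F(\lambda/4)\ge2F(\lambda)-e^{-N^{0.03}}\qquad(\lambda\ge N^{-0.95}).$$
Also $F(N^{-0.9})\ge1/e$. Iterating, with $\nu=N^{-0.95}$, gives
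$$f(1/4)-f(\nu)\ge f(N^{-0.9})-f(\nu)\ge0.02\log N.$$
Apply Lemma \ref{swap} to $\chi(x)=\theta\cdot x$, with $y=N^{0.01}$ and $\kappa=r\log q$.
\end{proof}

\begin{lemma}\label{mid}
There is $c_1>0$ such that the following holds overwhelmingly for nonsingular $B$. Let $y\in[\log N,c_1N]$ be an integer, and let $K\supset B\Z^m$ satisfy $\rho(K)\ge e^{-y}$. Suppose that $\Z^m/K$ is cyclic or has order at most $e^{4y}$. Then
$$\log[\Z^m:K]\le y+C\delta\log(N/\delta)\log N,\qquad\delta:=y\sqrt{y/N}+\log^2N.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{swap} with $\nu=\sqrt{y/N}$ and $\zeta=0$, and sum over $y$ and $H$. We may then assume that $f(1/4)-f(\nu)\le C\delta$. By concavity,
\begin{equation}\label{flat}
f(\lambda)\le f(1/4)+C\delta\lambda\le y+C\delta\lambda\qquad(\lambda\ge1/4).
\end{equation}

Let $x=\log[\Z^m:K]$ and $g(s)=\log\sum_{u\in K^*}e^{-\pi s^2|u|^2}$. By Poisson summation, a Gaussian gives no more mass to a coset of a lattice than to the lattice. For $s^2\ge2$ this gives
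$$e^{-s^2\sin^2\pi t}\le\sum_{k\in\Z}e^{-\pi s^2(t+k)^2}\le(1+3e^{-s^2})e^{-(s^2/7)\sin^2\pi t}.$$
Thus $x-f(s^2)\le g(s)\le x-f(s^2/7)+3me^{-s^2}$. Take $s^2=2+\log(N/\delta)$. Then \eqref{flat} shows that $g(s)-g(\sqrt2s)\le C\delta s^2$.

We now use the rotation identity of \cite{RS2}. Substituting $(u+u',u-u')$ for $(u,u')$ shows that $e^{2g(s)}$ is the sum of the squares of the masses of the cosets of $2K^*$ in $K^*$, for the weight $e^{-\pi s^2|u|^2/2}$. The zero coset has the largest mass, so
$$2g(s)\le g(\sqrt2s)+g(s/\sqrt2).$$
The decrements of $g$ along $s,\sqrt2s,2s,\dots$ therefore do not increase. Since $K^*\subset B^{-1}\Z^m$ and $\|B\|\le m$, we have $g(m^2)\le1$. Hence $g(s)\le C\delta s^2\log N$, and $x\le f(s^2)+g(s)$ gives the claim.
\end{proof}

From now on put
$$x_0=N^{0.9995},\qquad\eta=N^{-0.0001}.$$

\begin{theorem}\label{linear}
There is $\tau_0>0$ such that, typically, $B$ is nonsingular and every lattice $K\supset B\Z^m$, of index $e^x$ say, has the following properties.
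\begin{enumerate}
\item If $x\le x_0$, then $\rho(K)\le(1+1/N)e^{-(1-\eta)x}$.
\item If $x\ge x_0/2$, then $\rho(K)\le e^{-x_0/10}$.
\item If $\exp(\Z^m/K)\ge N^{k-1}$ and $N^{0.999}\le k\le\tau_0N$, then $\rho(K)\le(k/N)^{10k}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Typical nonsingularity is the theorem of \cite{CJMS1}. If $x\le N^{0.01}$, Lemmas \ref{sparse} and \ref{code} give $\sigma(\theta)>N^{0.9}$ for all nonzero $\theta\in K^*/\Z^m$. Then (1) follows from $\rho(K)\le e^{-f(1/2)}$. For larger $x$, use Lemma \ref{mid} with $y=\lceil(1-\eta)x\rceil$.

In (2), $\Z^m/K$ has a quotient of order in $[e^{x_0/4},e^{x_0/2}]$, or a quotient of prime order at least $e^{x_0/4}$. Use (1) or Lemma \ref{mid}, respectively.

For (3), apply Lemma \ref{mid} to a largest cyclic quotient, with $y=\lceil10k\log(N/k)\rceil$. Here $y\le0.02k\log N$, and $\delta\log(N/\delta)/k$ tends to zero with $k/N$.
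\end{proof}

\begin{lemma}\label{parallel}
Typically, every subgroup $I\subset G_B$ satisfies $n_I\le N^C|I|^{0.001}$, and $n_I\le N^C$ if $|I|\le e^{N^{0.005}}$.
\end{lemma}

\begin{proof}
Fix a constant $k$. We claim that, typically, for each integer $d\le e^{N^{0.005}}$ there are at most $N^C$ vectors $u\in d^{-1}\Z^m$ with
$$|u|\le2kN^{C_1},\qquad Bu\in\{-k,\dots,k\}^{m-1}\times(\Z\cap[-2kN^{C_1},2kN^{C_1}]).$$
A vector with support of size $s$ is determined by its support and $s$ entries of $Bu$. So for a constant $L$, those with $s<L$ number at most $N^C$. If $L\le s\le N^{0.99}$, each further row outside the support, except the last, has an allowed value with probability $O(k/\sqrt L)\le1/2$. A union bound excludes this case. If $s>N^{0.99}$, take a prime $q\in[\frac12e^{N^{0.01}},e^{N^{0.01}}]$ and apply Lemma \ref{code} to $\theta=du/q$. There are only $e^{O(N)}$ choices of $\zeta$. This proves the claim, and with it the second assertion.

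For the first assertion, let $S$ be the set of columns counted by $n_I$ with a given last entry. Its $k$-fold sumset $kS$ meets at most $|I|$ classes of $G_B$. By the claim with $d=1$, $|kS|\le N^C|I|$. It remains to choose $k$ so that $|kS|\ge|S|^{1000}$ for every subset $S$ of a cube.

Let $h$ be the binary entropy function. A sum of $k$ independent bits with means $p_l$ has entropy at least $\max\{h(\min(a,1)/8),\frac12\log a-C\}$, where $a=\sum\min(p_l,1-p_l)$. For large $k$, this is at least $1000h(a/k)\ge\frac{1000}k\sum h(p_l)$, uniformly in $a$. Apply this to each coordinate of a sum of $k$ independent uniform points of $S$, conditioning on the earlier coordinates of all $k$ points. The chain rule gives $\log|kS|\ge1000\log|S|$.
\end{proof}

\section{The inverse Littlewood--Offord problem for lattices of large index}\label{s5}

\begin{theorem}\label{large}
Fix $\alpha,\tau>0$. The following hold overwhelmingly for nonsingular $B$.
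\begin{enumerate}
\item If $K\supset B\Z^m$ has index at least $m^{\tau m}$, then $\rho(K)\le2^{-(1-\alpha)m}$.
\item If $|\det B|\le m^{m/10}$, then at most $2^{\alpha m}$ vectors $x\in\{0,1\}^m$ satisfy $|B^{-1}x|\le m^{21}$.
\end{enumerate}
\end{theorem}

The \emph{height} $H(E)$ of a rational subspace is the covolume of $E\cap\Z^m$; recall that $H(E^\perp)=H(E)$. Put $\ell=\log\log N$. We quote two results.

\begin{theorem}[Reverse Minkowski theorem \cite{RS1}]\label{rm}
Suppose that a Euclidean lattice has rank at most $m$, and that every sublattice $L$ has covolume at least $T^{\operatorname{rank}L}$. Then it has at most $\frac32\exp(100\pi(\log m+2)^2R^2/T^2)$ points of norm at most $R$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.1]{OA1}}]\label{cover}
For large $N$ and $m\le N$, there is a list of at most $2^{N^2/\ell}$ rational subspaces of $\R^m$ with the following property. For every rational $E$ with $H(E)\le e^{N\ell^2}$, some listed $U$ satisfies $\dim E+\dim U-2\dim(E\cap U)\le N/\ell$.
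\end{theorem}

Replacing each useful $U$ by one such $E$, we may assume that $H(U)\le e^{N\ell^2}$, at the price of doubling the distance.

Let $\T_E$ be the image of $E$ in $\T^m$. Projection to the coordinates of a largest Pl\"ucker coordinate covers a coordinate torus with degree at most $H(E)$. Hence $\T_E$ is a union of at most $H(E)$ translates of the image of a unit cube under a linear map into $E$ of norm at most $m$. We call these translates \emph{sheets}.

\begin{lemma}\label{net}
Fix $\alpha,\tau\in(0,1)$, and put $D=\lceil100/\alpha\rceil$ and $\gamma=m^{-D-20}$. Overwhelmingly, there are no rational subspace $E$ and nonempty finite set $\mathcal T\subset\T_E$ such that:
\begin{itemize}
\item $\dim E\le(1-\alpha)m$ and $H(E)\le e^{N\ell^2}$;
\item $|B\theta|\le\gamma$ for all $\theta\in\mathcal T$;
\item for each $1\le k\le m^D$, no ball of radius $m^{-3}$ contains $k\theta$ for more than a proportion $m^{-\tau m}$ of the $\theta\in\mathcal T$.
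\end{itemize}
\end{lemma}

\begin{proof}
Suppose that they exist, and take a listed $U$ near $E$. Partition $\mathcal T$ by sheets, and by the $o(m)$ coordinates of $E$ orthogonal to $E\cap U$. We find a subset of relative size at least $m^{-\tau m/2}$ whose differences are within $\gamma$ of $\T_U$. Let $\theta,\theta'$ be independent uniform points of this subset. Define a subadditive function on $\Z^m$ by
$$\|z\|_*=\big(\E|(\theta-\theta')\cdot z|^2\big)^{1/2},$$
the absolute value being taken in $\T$. Call $P\subset[m]$ \emph{$k$-free} if $\|kz\|_*>m^{-6}$ for all nonzero $z\in\{0,\pm1\}^P$.

A $k$-free set $P$ of size at most $\tau m/30$ can be extended by at least $\tau m/30$ different indices. Otherwise, each $j$ outside a set $P'\supset P$ of size at most $\tau m/15$ has a vector $z\in e_j+\{0,\pm1\}^P$ with $\|kz\|_*\le m^{-6}$. By Markov's inequality, for some $\theta'$ and half of the $\theta$, all these relations hold for $k(\theta-\theta')$ up to $m^{-5}$. Now fix the $P'$-coordinates of $k\theta$ to precision $m^{-6}$. This puts a proportion at least $\frac12m^{-0.4\tau m}$ of our subset in one ball of radius $m^{-3}$, a contradiction.

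Take a small constant $\beta\le\alpha/20$. By greedy selection, a random set of size $\lfloor\beta m\rfloor$ contains a $k$-free set of size $\beta'm$ with probability $1-e^{-cm}$, for a constant $\beta'>0$. Fix disjoint sets $P_1,P_2$ which do so for every $k\le m^D$. For independent uniform bit vectors $x,x'$ on $P_i$, the probability that $\|k(x-x')\|_*\le m^{-6}/2$ for some $k\le m^D$ is then at most $m^D2^{-\beta'm}$.

Let $\phi$ be a sum of $m^{14}$ independent copies of $\theta-\theta'$. For every other difference $z=x-x'$, the first $m^D$ nonzero Fourier coefficients of $\phi\cdot z$ are at most $e^{-m}$. So $\P(|\phi\cdot z|\le4m^{-D})\le Cm^{-D}$.

Put $j=\lfloor\beta'm/(2D\log m)\rfloor$. Sample $j$ copies of $\phi$, and round them to a fixed $m^{-D-3}$-net of $\T_U$. We obtain net points $\phi_1,\dots,\phi_j$ with $|B\phi_l|\le m^{-D}$ and
\begin{equation}\label{coll}
\P_{x,x'}\big(|\phi_l\cdot(x-x')|\le3m^{-D}\text{ for all }l\big)\le(Cm^{-D})^j
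\end{equation}
on both $P_1$ and $P_2$.

Now fix $U,P_1,P_2$ and net points satisfying \eqref{coll}. Condition on all entries of $B$ except those joining $P_1\cup P_2$ to its complement. The rows outside $P_1\cup P_2$ are independent. By \eqref{coll} and Cauchy--Schwarz, each meets its $j$ constraints with probability at most $m^{-(D-1)j}$. Using the sheets, we can take a net of size at most $m^{(D+7)(1-\alpha/2)m}$. Since
$$(D+7)(1-\alpha/2)-(D-1)(1-\alpha/10)\le-1,$$
the union over the net points has probability at most $m^{-jm}\le e^{-cm^2}$. This beats the $2^{o(m^2)}$ choices of $U,P_1,P_2$.
\end{proof}

\begin{proof}(of Theorem \ref{large})
Put $T=\log^2m$. For (1), suppose that a coset of $K$ has more than $2^{\alpha m}$ points of the cube. Choose a sublattice $K_0\subset K$ minimizing $\operatorname{covol}(K_0)/T^{\operatorname{rank}K_0}$. Let $F$ be its span and $E=F^\perp$. Then $H(F)\le\operatorname{covol}(K_0)\le T^m$, and Theorem \ref{rm} applies to the projection of $K$ to $E$. So the cube points lie in $e^{o(m)}$ translates of $F$, and $\dim F\ge\alpha m/2$.

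Let $\mathcal T=(K^*\cap E)/(\Z^m\cap E)$. This is a subgroup of $\Theta_B$ of order at least $m^{\tau m}T^{-m}$. Its points are $1/m$-separated, because $\|B\|\le m$. By Lemma \ref{rank}, multiplication by $k$ has fibers of size at most $k^{N^{0.6}}$ on it. This contradicts Lemma \ref{net}, applied with $\alpha/2$ and $\tau/2$.

For (2), we use the semicircle law with the concentration inequality of \cite{GZ}. With probability $1-e^{-cm^2}$, all but $m/1000$ singular values of $B$ exceed $c\sqrt m$. Then $|\det B|\le m^{m/10}$ implies that $S=I+m^{-42}B^{-2}$ has determinant at least $m^{0.7m}$.

Suppose that (2) fails. Its points satisfy $x^TSx\le m+1$. Repeat the first paragraph for $\Z^m$, with the inner product given by $S$. We get $F$ with $\dim F\ge\alpha m/2$, $H(F)\le T^m$ and $\det(S|_F)\le T^{2m}$. Jacobi's identity gives
$$\det(S^{-1}|_E)=\det(S|_F)/\det S\le T^{2m}m^{-0.7m}.$$
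The eigenvalues of this compression are at most $1$. By Lemma \ref{rank} and interlacing, at most $N^{0.6}$ of them are below $1/2$. Also $S^{-1}\succeq B^2/(2m^2)$. Comparing volumes in the span of the corresponding eigenvectors, we find an $m^{-2}$-separated set of at least $m^{0.3m}$ points $u\in E$ with $|Bu|\le\gamma$.

If $k(u-u')$ is within $2m^{-3}$ of an integer vector $z$, with $1\le k\le m^D$, then $|Bz|<1$. So $z=0$ and $u=u'$. The image of our set in $\T_E$ again contradicts Lemma \ref{net}.
\end{proof}

\section{Proof of Theorem \ref{good}}\label{s6}

Let $M$ have rank $N-1$ and primitive kernel vector $v$. Put $T=G(\Lambda_M)$, so that $\Theta_M\cong\T\times T$. If $B'$ arises from a symmetric integer matrix $B$ by deleting a row and the corresponding column, then
\begin{equation}\label{tors}
k^{-1}\le|\Theta_B[k]|/|\Theta_{B'}[k]|\le k.
\end{equation}
Indeed, the points of $\Theta_B[k]$ which vanish at the deleted index form a subgroup of index at most $k$ in both groups.

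\begin{lemma}\label{zeros}
Put $r=\lceil N^{0.997}\rceil$. Outside an event of probability $N^C2^{-N}$, $v$ has fewer than $r$ zeros, and there is an integer $D\le e^{N^{0.02}}$ with the following property. Every $\theta\in\Theta_M$ whose order is a prime power not dividing $D$ has fewer than $r$ zeros.
\end{lemma}

\begin{proof}
Call a prime power \emph{bad} if it is the order of some $\theta\in\Theta_M$ with at least $r$ zeros. Its divisors are then also bad. Put $W=N^{0.009}$.

We first exclude products $d\in[e^W,e^{3W}]$ of distinct bad primes $p\ge W$. Adding the corresponding points gives $\theta\in\Theta_M$ of order $d$. There are at most $\prod_{p|d}\binom Nrp^{N-r}\le d^{N-r/2}$ candidates for $\theta$. By Lemmas \ref{sparse} and \ref{code}, we need only consider those whose nonzero multiples have $\sigma>N^{0.9}$. For these, $f(\lambda)\ge\log d-1$ when $\lambda\ge N^{-0.8}$. By \eqref{fixed}, the total probability is at most $\sum_de^Nd^{-r/3}$, which is negligible.

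It follows that the bad primes in $[W,e^{2W}]$ have product less than $e^W$. Taking $\theta=v/p$ for a prime $p\in[e^W,e^{2W}]$ shows that $v$ has fewer than $r$ zeros.

We next exclude bad prime powers $q\ge e^W$. We may assume that $q$ is prime or $q\le e^{2W}$. Let $\theta$ have order $q$ and vanish on an $r$-set $Z$. Choose $z\in Z$ with $v_z\ne0$. Then $M^{\{z\}}$ is nonsingular and annihilates $\theta$. So $q\le N^N$, and by Lemma \ref{mid} the atoms of $\theta\cdot x$ are at most $e^{-W/2}$.

Fix $q$ and $Z$, condition on $M^Z$, and impose the $r$ independent columns in $Z$ successively on $\Theta_{M^Z}[q]$. By Lemma \ref{rank}, this group can shrink at most $3WN^{0.6}\le r/2$ times. While it contains such a $\theta$, a step leaves it unchanged with probability at most $e^{-W/2}$. The probability is therefore at most $2^re^{-Wr/4}$, which beats the $2^NN^N$ choices of $Z$ and $q$.

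There are now at most $2W$ bad primes. Let $D$ be the least common multiple of the bad prime powers.
\end{proof}

\begin{lemma}\label{arith}
Under the conclusions of Lemmas \ref{rank} and \ref{zeros}, there is a reduced lattice $\Lambda\supset\Lambda_M$ with the following property. For all but $o(N^2)$ pairs $\{y,z\}$, either $B=M^{\{y,z\}}$ is singular or $\Lambda$ is admissible for $B$.
\end{lemma}

\begin{proof}
Choose $u_0\in\Lambda_M^*$ of maximal order in $T$, and put $\Lambda^\flat=\Lambda_M+\Z u_0$. Suppose that the two largest invariant factors of $T$ at $p$ are $p^a$ and $p^b$, with $a\ge b+2$. The $p$-part of $u_0$ then generates an orthogonal summand. Adjoin its isotropic multiple of order $p^{\lfloor(a-b)/2\rfloor}$. Doing so at every such prime gives a reduced integral lattice $\Lambda\subset\Lambda^\flat$. Moreover, some $u\in\Lambda^*\cap\Lambda^\flat$ has maximal order $E$ in $G(\Lambda)$.

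Let $\Theta^\flat\subset\Theta_M$ consist of the $\theta$ with $\sum\theta_ie_i\in\Lambda^\flat$. It is the product of the circle $\R v$ and a cyclic group of order $\exp T$. For nonsingular $B$,
$$(\Lambda^\flat\cap\Q\Lambda_B)/\Lambda_B\cong\{\theta\in\Theta^\flat:\theta_y=\theta_z=0\}.$$
Call the order of this group $h$. It contains $I$, so $I$ is generated by two elements. By the definition of $d$, the element $(E/d)u$, of order $d$ in $G(\Lambda)$, has a representative in $\Lambda^\flat\cap\Q\Lambda_B$. Hence $|I|d$ divides $h$. By \eqref{tors}, it suffices to show that $h^3|T[h]|\le e^{N^{0.998}}$ for most pairs.

Take $z$ at random with $v_z\ne0$. The group $H_z=\{\theta\in\Theta^\flat:\theta_z=0\}$ is an extension of cyclic groups of orders $|v_z|$ and $\exp T$. So it has a cyclic subgroup whose index divides $h_1=\gcd(v_z,\exp T)$. Let $h_2$ count the elements of this subgroup which vanish at a random $y$. Then $h$ divides $h_1h_2$.

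By Lemma \ref{zeros}, for each $p$ and $i=1,2$ we have $\P(\ord_ph_i>\ord_pD)\le2r/N$. As $|T|\le N^N$ and $|H_z|\le N^{2N}$,
$$\E\log(h^3|T[h]|)\le CN^{0.6}\log D+Cr\log N=o(N^{0.998}).$$
Markov's inequality finishes the proof.
\end{proof}

\begin{proof}(of Theorem \ref{good})
Assume also the conclusion of Lemma \ref{gaps}, for a small constant $\ep$. Normalize $v$ to be a unit vector. Write $a\gtrsim b$ for $a\ge N^{-C}b$, and say \emph{most} for all but a proportion which tends to zero with $\ep$. Most $z$ have $|v_z|>N^{-20}$, which gives the second property in the theorem. We use only such indices.

Let $M^+$ be the pseudo-inverse, with largest singular values $\beta_1\ge\beta_2$. Let $\Pi$ be the product of the nonzero eigenvalues of $M$. Put $P_z=e_z/v_z$, and $\la a,b\ra=a^TM^+b$ on $v^\perp$. Then $A=M^{\{z\}}$ satisfies
$$\det A=\Pi v_z^2,\qquad(A^{-1})_{xy}=v_xv_y\la P_x-P_z,P_y-P_z\ra.$$
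Let $\Delta_{yz}=\la P_y-P_z,P_y-P_z\ra$, and let $\Delta_{xyz}$ be the Gram determinant of $P_x-P_z$ and $P_y-P_z$. Jacobi's identity gives
$$\det M^{\{y,z\}}=\Pi v_y^2v_z^2\Delta_{yz},\qquad\det M^{\{x,y,z\}}=\Pi v_x^2v_y^2v_z^2\Delta_{xyz}.$$

Let $a\perp v$ have at most two nonzero coordinates, and fix $z'$. The numbers $v_z\la a,P_z-P_{z'}\ra$ are the coordinates of a vector $u$ with $Mu=a$ and $|u|\ge|M^+a|$. By Lemma \ref{gaps}, most of them are $\gtrsim|M^+a|$ in absolute value. Some such unit vector $a$ has $|M^+a|\gtrsim\beta_1$. Applying this observation twice, we see that
$$2\la P_y-P_{y'},P_z-P_{z'}\ra=\Delta_{yz'}+\Delta_{y'z}-\Delta_{yz}-\Delta_{y'z'}$$
is $\gtrsim\beta_1$ in absolute value for most quadruples. So the graph of pairs with $|\Delta_{yz}|<N^{-C}\beta_1$ has few $4$-cycles, and hence few edges. Thus $|\Delta_{yz}|\gtrsim\beta_1$ for most pairs.

Fix such a pair, and put $B=M^{\{y,z\}}$, $e=P_y-P_z$ and $\Delta=\Delta_{yz}$. Write $P_x-P_z=a_xe+P'_x$ with $\la P'_x,e\ra=0$. Then $|a_x|\le N^C$ and $(B^{-1})_{xx'}=v_xv_{x'}\la P'_x,P'_{x'}\ra$. By interlacing, $\|B^{-1}\|\ge\beta_2$. Applying Lemma \ref{gaps} twice to columns of $B^{-1}$ gives $|\la P'_x,P'_{x'}\ra|\gtrsim\beta_2$ for most $x,x'$.

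Also, $v_{x'}(a_x+a_{x'}-1)$ is the $x'$-coordinate of a vector $u$ with $Mu=e/\Delta$ and $|u|\ge1/|e|$. So $|a_x+a_{x'}-1|\gtrsim1$ for most $x'$. Expanding the Gram determinants gives
\begin{align*}
\Delta_{xx'z}-\Delta_{xx'y}={}&(2a_x-1)\Delta_{x'yz}+(2a_{x'}-1)\Delta_{xyz}\\
&-2\Delta\la P'_x,P'_{x'}\ra(a_x+a_{x'}-1).
\end{align*}
Therefore most quadruples contain a triple $J$ with $|\det M^J|\gtrsim|\Pi|\beta_1\beta_2$. Every minor of order $N-3$ is at most $|\Pi|\beta_1\beta_2$, so Cramer's rule gives the first property. For most quadruples, all six pairs have $\Delta_{yz}\ne0$ and satisfy Lemma \ref{arith}. This gives the third property.
\end{proof}

\section{Proof of Theorem \ref{few}}\label{s7}

There are at most $e^{4N^{0.998}}$ pairs $(I,d)$ allowed by Definition \ref{adm}. We call these subgroups $I$ admissible. Fix one. It determines $\Lambda'$, and the group $G'=G(\Lambda')=I^\perp/I$. A column $x$ can come from a lattice with this $I$ only if its class lies in $I^\perp$. Write $\bar x$ for its image in $G'$.

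For $g\mid\exp G'$, let $K_{I,g}\supset B\Z^m$ be the lattice of such integer vectors with $\bar x\in gG'$. Its index is $|I||G'/gG'|$, and its quotient has exponent at least $g$. Let $g(x)$ be the largest $g\mid\exp G'$ with $x\in K_{I,g}$.

\begin{lemma}\label{local}
The number of lattices in $\mathcal L(B,x,a)$ with a given $I$ is at most
\begin{equation}\label{crude}
e^{CN^{0.998}}\prod_{p\mid g(x)}\big(1+\tfrac12(\ord_p\det A)^2\big).
\end{equation}
It is also at most $\sum_{g\mid g(x)}\psi_g(\bar x)$. Here $\psi_g\ge0$ is a function on $G'/g^2G'$, depending only on $I$ and $g$, with mean at most $\prod_{p^e\|g}Ce^2p^{-\lceil e/3\rceil}$.
\end{lemma}

\begin{proof}
A lattice is determined by its localizations, so we work over $\Z_p$. Write $\Lambda=\Lambda'+\Z_pw$, where the last basis vector of $\Lambda_A$ lies in $p^ew+\Lambda'$. Decompose $w=\gamma+w_\perp$, with $\gamma\in\Lambda'^*$ and $w_\perp\perp\Lambda'$. Then $\Lambda$ is determined by $e$ and $\bar\gamma\in G'$. With $\kappa=\la w_\perp,w_\perp\ra=Q/p^{2e}$, we have
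\begin{equation}\label{glue}
p^e\bar\gamma=\bar x,\qquad\la\gamma,\gamma\ra+\kappa\in\Z_p.
\end{equation}

Let $p^t$, $p^{e_0}$ and $p^o$ be the exponent of $G(\Lambda)$, the exponent of $G'$, and the order of $\bar\gamma$. The projection $\Lambda^*\to\Lambda'^*$ is onto, with kernel generated by $w_\perp/\kappa$. Also $\Lambda\cap\Lambda'^\perp$ is generated by $p^ow_\perp$. Hence
\begin{equation}\label{dual}
p^tG'\subset\Z\bar\gamma,\qquad o+\ord_p\kappa\le t,
\end{equation}
and $G(\Lambda)$ modulo a cyclic subgroup is $G'/\Z\bar\gamma$. Since $\Lambda$ is reduced, $t\le e_0+1$. So $-e_0\le\ord_p\kappa\le e_0+1$, which leaves at most $e_0+1$ values of $e$. If $e_0=0$, or if $e=0$, there is at most one lattice. In particular, this holds when $p\nmid g(x)$.

\emph{The first bound.} Fix $e,t$ and $j=\ord_pd$. By the definition of $d$, there is $w_1\in p^t\Lambda^*\cap(p^jw+\Lambda')$. Its projection $\gamma_1\in p^t\Lambda'^*$ satisfies
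$$\bar\gamma_1=p^j\bar\gamma,\qquad\la\gamma_1,\gamma_1\ra\equiv-p^{2j}\kappa\pmod{p^t}.$$
Let $\gamma',\gamma'_1$ come from a second lattice with the same $e,t,j$. By \eqref{dual}, $p^j\gamma'_1=\lambda\gamma_1+z$ with $\lambda\in\Z_p$ and $z\in\Lambda'\cap p^t\Lambda'^*$. Taking norms gives $(p^{2j}-\lambda^2)p^{2j}\kappa\equiv0\pmod{p^t}$. By \eqref{dual} again, $\ord_p(p^{2j}-\lambda^2)\ge o-2j$.

One of $p^j\pm\lambda$ has valuation at most $\ord_p(2p^j)$. So $2p^{3j}(\lambda\mp p^j)\bar\gamma=0$ for some sign. Since $p^{2j}\bar\gamma'=\lambda p^j\bar\gamma$, we get $2p^{5j}(\bar\gamma'\mp\bar\gamma)=0$. There are thus at most $2|G'[2p^{5j}]|$ choices of $\bar\gamma$.

Put $k=\ord_p\det A$. Then $0\le t\le k-2e$, and $\sum_{1\le e\le k/2}2(k-2e+1)\le k^2/2$. Over all primes, the torsion factors multiply to at most $|G_B[2]||G_B[d]|^5\le e^{CN^{0.998}}$. Summing over $d$ gives \eqref{crude}.

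\emph{The second bound.} For $1\le e\le e_0$ and $b\in G'$, put
$$N_e(b)=\max_{c\in\Q/\Z}\#\{\gamma\in G':p^e\gamma=b,\ \la\gamma,\gamma\ra=c\}.$$
This function vanishes off $p^eG'$. It is periodic modulo $p^{2e}G'$, because translation by an element of $p^eG'$ changes the norm by a constant on each fiber. By \eqref{glue}, the local count is at most $1+\sum_{e=1}^{e_0}(e+1)N_e(\bar x)$. The exponents $e\ge e_0$ all contribute to the last term.

For $e\ge2$, take $\delta\in p^{e_0-i}G'$ of order $p^i$, where $i=\lfloor e/2\rfloor$. Then $\la\delta,\delta\ra=0$. On the line $\gamma+\Z\delta$, the norm takes each value with frequency at most the reciprocal of the order of $2\la\gamma,\delta\ra$. As $\la\gamma,\delta\ra$ is uniform in $p^{-i}\Z/\Z$, the mean of $N_e$ is at most $2(i+1)p^{-i}$.

For $e=1$ and $p$ odd, take $\delta$ of order $p$. If $\la\delta,\delta\ra=0$, the same argument applies. Otherwise the norm takes each value at most twice on each line. Either way the mean is at most $2/p$, and for $p=2$ this bound is trivial. Expanding the product over $p$ defines $\psi_g$.
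\end{proof}

Let $k_0=\lceil N^{0.999}\rceil\le k\le N/10$. An integer $g\le N^k$ has at most $2k$ prime factors above $\sqrt N$, while $\det A$ and $\det B$ have at most $2N$, counted with multiplicity. Smaller primes contribute only factors $N^{C\sqrt N}$ below. So $\det B$ has at most $(CN/k)^{2k}$ divisors $g\le N^k$. If $g(x)\le N^k$, then the arithmetic-geometric mean inequality bounds \eqref{crude} by $(CN/k)^{4k}$. These bounds absorb any factor $e^{CN^{0.998}}$, such as the number of admissible $I$.

\begin{proof}(of Theorem \ref{few}, part (1))
Take $\tau<\tau_0$ small in terms of $\ep$. Let $X_B$ be the set of columns with $g(x)>N^{\tau N}$ for some admissible $I$. Outside $X_B$, the bounds above give $|\mathcal L|\le e^{\ep N}$.

Each $x\in X_B$ lies in $K_{I,g}$ for some minimal divisor $g>N^{\tau N}$ of $\det B$. There are at most $2^{0.01m}$ such pairs $(I,g)$. By Theorem \ref{large}, each lattice contains at most $2^{0.01m}$ columns with a given $t$.

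For any $x$, the primes below $N/\log^3N$ contribute $e^{o(N)}$ to \eqref{crude}. Since $|\det A|\le N^{N/2+C}$, the other primes have total multiplicity at most $(1/2+o(1))N$. As $1+k^2/2\le2^k$, we get $|\mathcal L|\le2^{0.6m}$.
\end{proof}

For part (2), we must average over $B$. Put $\nc(B)=|G_B|/\exp G_B$ and $\nc^*(B)=\min(\nc(B),e^{x_0})$. Note that $|G_B[k]|\le k\nc(B)$.

Let $Z(w)$ be the maximum of $\prod_{p\mid a}(1-p^{-w})^{-1}$ over $1\le a\le N^N$. Such an $a$ has $O(N)$ distinct prime factors. Hence $Z(w)\le(\log N)^C$ for $w\ge1-O(1/\log N)$, and $Z(w)^2\le e^{N^{0.003}}$ for $w\ge0.9975$.

\begin{lemma}\label{noncyclic}
We have $\E\,1_{\det A\ne0}\nc^*(A)^{1/\log^2N}\le N^C$ for a random bit matrix $A$.
\end{lemma}

\begin{proof}
We may assume that $A$ satisfies Lemma \ref{sparse} for all primes, and that each $A^{\{j\}}$ satisfies Theorem \ref{linear}. Take $\theta\in\Theta_A$ of maximal order. For each prime, at least $c_0m$ coordinates $\theta_j$ have the full $p$-part of that order. Let $g_j$ be the product of the prime powers for which this happens at $j$. By averaging, some $j$ satisfies $|\Theta_A[g_j]|/g_j\ge\nc(A)^{c_0}$.

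Put $B=A^{\{j\}}$. A multiple of $\theta$ has order $g_j$ and $j$-th coordinate $1/g_j$. So the deleted column lies in $K_{g_j}$, where $K_g=B\Z^{m-1}+g\Z^{m-1}$. By \eqref{tors}, this lattice has index at least $\nc(A)^{c_0}$.

Now fix $j,B$ and $x\le x_0/100$. We bound the probability that the column lies in some $K_g$ of index at least $e^x$. It suffices to take $g\mid\exp G_B$ minimal with this property. The index is at least $g$, and there are at most $N^2e^x$ such $g$. By Theorem \ref{linear}, the probability is at most
$$2e^{-x/\log N}Z(1-2/\log N)+N^2e^{x-x_0/10}\le Ne^{-x/\log N}.$$
Thus $\P(\nc(A)\ge e^x)\le N^3e^{-cx/\log N}$ for $x\le x_0$, and the lemma follows.
\end{proof}

\begin{proof}(of Theorem \ref{few}, part (2))
Assume the typical conclusions of Theorem \ref{linear} and Lemmas \ref{sparse} and \ref{parallel}. Then $n_I\le e^{CN^{0.998}}$ for admissible $I$, which handles $x\in X_B$. For the other columns, we take $n_I$ times the following functions, for each admissible $I$ and each $g\mid\exp G'$ with $g\le N^{\tau N}$.
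\begin{itemize}
\item[(a)] If $|I||G'/g^2G'|\le e^{x_0}$, take $\psi_g$. It is a nonnegative combination of indicators of cosets of a lattice of this index.
\item[(b)] If not, and $g\le N^{k_0}$, take $(CN/k_0)^{4k_0}1_{K_{I,g}}$.
\item[(c)] If not, and $N^{k-1}<g\le N^k$ with $k>k_0$, take $(CN/k)^{4k}1_{K_{I,g}}$.
\end{itemize}
If $g(x)$ falls under (a), so do all its divisors. Thus, by Lemma \ref{local}, the sum of these functions bounds $\mu$ outside $X_B$. The total weight is at most $e^{\ep N}$ when $\tau$ is small.

In case (b), $K_{I,g}$ has index at least $e^{x_0/2}$. By Theorem \ref{linear}, cases (b) and (c) contribute to $\Sigma(B)$ at most
$$(CN/k_0)^{6k_0}e^{-x_0/10}+\sum_{k_0<k\le\tau N+1}(CN/k)^{6k}(k/N)^{10k}\le1.$$
By Theorem \ref{linear}(1), case (a) contributes at most
\begin{equation}\label{casea}
2\sum_In_I|I|^{-1+\eta}\sum_g\operatorname{mean}(\psi_g)\min(|G_B[g^2]|,e^{x_0})^\eta.
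\end{equation}
By Lemma \ref{parallel}, the factor $n_I|I|^{-1+\eta}$ is at most
\begin{equation}\label{weights}
N^C|I|^{-1+\eta}+N^Ce^{-0.001N^{0.005}}|I|^{-0.9979}.
\end{equation}
We use this bound from now on, so that no index is distinguished.

Delete $s=\lceil C\log N\rceil$ random indices one at a time. This gives principal submatrices $B_0,\dots,B_s=B$. View $I$ as a subgroup of $\Theta_B$, and let $I_j$ consist of its points supported on the indices of $B_j$. Each $I[p]$ has dimension at most $2$, and its nonzero points have support at least $c_0m$. There are $O(N)$ relevant primes. So $I_0=0$ with probability at least $1/2$.

By symmetry, at the cost of a factor $2$, we may fix the deleted indices and sum only over $I$ with $I_0=0$. Since \eqref{casea} is always $e^{o(N)}$, we may also assume that each $B_j$ satisfies Theorem \ref{linear}. By \eqref{tors}, $|G_B[g^2]|\le g^{2s+2}\nc(B_0)$. The bound on $\operatorname{mean}(\psi_g)$ then shows that the inner sum in \eqref{casea} is at most $(\log N)^C\nc^*(B_0)^\eta$.

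The group $I_j$ corresponds to an integral lattice $\Lambda_j\supset\Lambda_{B_j}$ of the same rank, and $\Lambda_{j-1}=\Lambda_j\cap\Q\Lambda_{B_{j-1}}$. Put $k=[I_j:I_{j-1}]$ and $G''=G(\Lambda_{j-1})$. As in \eqref{glue}, given $\Lambda_{j-1}$, $k$ and the new column, there are at most $|G''[k]|$ choices of $\Lambda_j$. There are none unless the column lies in a fixed lattice, containing the columns of $B_{j-1}$, of index $|I_{j-1}||G''[k]|$. For admissible $I$ this index is at most $e^{x_0}$, by \eqref{tors}.

Let $F_j(w)$ be the sum of $|I_j|^{-w}$ over all chains $\Lambda_{B_0}=\Lambda_0,\dots,\Lambda_j$ which obey this index bound at each step. Set it equal to $0$ if one of $B_0,\dots,B_j$ fails Theorem \ref{linear}. Write $k=k'k''$, where $k'$ is made of primes dividing $\det B_{j-1}$ and $k''$ of the other primes. The lattice and $|G''[k]|$ depend only on $k'$. The primes of $k''$ divide $\det B_j$, so the sum of $k''^{-w}$ is at most $Z(w)$. By Theorem \ref{linear}(1), for each $k'$ the number of choices times the probability that the column lies in the lattice is at most
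$$(1+1/N)|I_{j-1}|^{-1+\eta}k'^{(s+1)\eta}\nc^*(B_0)^\eta.$$
Therefore
$$\E(F_j(w)\mid B_{j-1})\le(1+1/N)\,Z(w-(s+1)\eta)^2\,\nc^*(B_0)^\eta\,F_{j-1}(w+1-\eta).$$

We have $F_0\le1$, and $\prod_{i\ge1}\sum_{k\ge1}k^{-0.9(i+1)}<\infty$. So iterating gives, for $w\ge0.99$,
$$\E(F_s(w)\mid B_0)\le C\,Z(w-(s+1)\eta)^2\,\nc^*(B_0)^{s\eta}.$$
Apply this to the two terms of \eqref{weights}. In the second, $Z^2\le e^{N^{0.003}}$ is absorbed by the exponential factor. We conclude that
$$\E\,\Sigma(B)\le N^C\big(1+\E\,1_{\det B_0\ne0}\nc^*(B_0)^{(s+1)\eta}\big)\le N^C,$$
by Lemma \ref{noncyclic}.
\end{proof}

\section{Proof of Theorem \ref{corank1}}\label{s8}

We need two results of Campos, Jenssen, Michelen and Sahasrabudhe. The first is their main theorem. The second follows from their quasi-randomness theorem for the least common denominator, together with the usual bound $\|M_n\|\le4\sqrt n$.

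\begin{theorem}[{\cite[Theorem 1.1 and Section 4]{CJMS2}}]\label{cjms}
There are $c,C>0$ such that the following hold.
\begin{enumerate}
\item $\P(s_{\min}(M_n)\le\ep n^{-1/2})\le C\ep+e^{-cn}$ for all $\ep\ge0$.
\item For each fixed $w$, with probability at least $1-Ce^{-cn}$, every $u$ with $M_nu\in\R w$ and $C\sqrt n\le|u|\le e^{cn}$ has squared distance at least $cn$ from $\Z^n$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{ball}
Typically, $B$ has the following property. Let $\mathcal C$ be a coset of a finite-index lattice $K\subset\Z^m$, let $\delta\ge e^{-cN}$, and fix $t$ and $a$. For a uniform column $x$ with last entry $t$, and $Q$ as in \eqref{AQ},
$$\P(x\in\mathcal C,\ |Q|\le\delta)\le CN^2\delta\rho(K)+e^{-cN}.$$
\end{lemma}

\begin{proof}
Take $h\ge1_{[-\delta,\delta]}$ with $\hat h$ supported in $[-1/\delta,1/\delta]$ and $|\hat h|\le C\delta$. In the Fourier expansion of $\E\,1_{\mathcal C}(x)h(Q)$, the frequencies $|\xi|\le N^2$ contribute at most $CN^2\delta\rho(K)$.

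The function $1_{\mathcal C}$ is an average of characters with unimodular coefficients. So for the other frequencies it suffices to bound $|\E e^{2\pi i(\xi Q+\theta\cdot x)}|$, uniformly in $\theta$. We decouple as in \cite{CTV}. Fix a set $P$ of $\lfloor\beta m\rfloor$ random-valued coordinates of $x$, with $\beta$ a small constant. Let $w$ be the difference of two independent uniform bit vectors on $P$. By Cauchy--Schwarz,
$$|\E e^{2\pi i(\xi Q+\theta\cdot x)}|^2\le\E_w\prod_{j\notin P,\ j<m}|\cos\pi u_j|,\qquad u=2\xi B^{-1}w.$$

Realize $B$ through \eqref{bits}, from a sign matrix of order $m+1$. The matrix \eqref{bits}, with $B$ in place of $M$, maps $(-\sum u_j,u)$ to $(0,-2Bu)$. The law of $w$ is invariant under sign changes. So Theorem \ref{cjms} and Markov's inequality apply. For a small constant $c'$, typically $\|B^{-1}\|\le e^{c'N}$, and all but a proportion $e^{-c'N}$ of the $w$ satisfy
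$$\operatorname{dist}(u,\Z^m)^2\ge cm\qquad\text{for all }N^2\le|\xi|\le e^{c'N}.$$
Here we used $|u|\ge2|\xi|/m$ for $w\ne0$. If $\beta$ is small, the product is then exponentially small.
\end{proof}

\begin{proof}(of Theorem \ref{corank1})
Put $m=N-2$ and $\mathcal N=2^{\binom N2}$. We must count at most $N^C\mathcal N$ matrices. Choose $C_1$ large in terms of the constant in Theorem \ref{good}. Choose $\alpha,\ep$ small compared with the constants $c$ in Theorem \ref{few} and Lemma \ref{ball}.

At the cost of a factor $N^3$, we may assume that Theorem \ref{good} holds with a fixed set $J$. We also assume all overwhelming properties for the principal submatrices of order $N-1$ and $N-2$. Fix a lattice $\Lambda$ for each remaining $M$. The $N-3$ basis vectors outside $J$ form the core, with Gram matrix $\mathsf C=M^J$.

\emph{Typical submatrices.} Given $A=M^{\{z\}}$ and $\Lambda\supset\Lambda_A$, there are at most
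\begin{equation}\label{third}
2^{\alpha N}
\end{equation}
choices of $M$. Indeed, the missing column $b_z$ determines $M$. It lies in $\Lambda\subset\Lambda_A^*=\Z^{N-1}$, a lattice of index at least $|\det A|^{1/2}$, and it satisfies $|A^{-1}b_z|\le N^{20}$. So one of the two parts of Theorem \ref{large} applies.

Call $B$ typical if it satisfies Theorem \ref{few}(2) and Lemma \ref{ball}. By \eqref{third} and Theorem \ref{few}(1), the number of $M$ for which one of the three matrices $M^{\{y,z\}}$ is atypical is at most
$$C2^{\alpha N}(e^{\ep N-cN}+2^{-0.3m})\mathcal N\le\mathcal N.$$
We discard them.

\emph{Families.} Group the matrices into families, by the isomorphism class of $\Lambda$ together with its ordered core. Fix one representative for each family. Each $M$ in the family gives a triple of vectors of this lattice, and the triple determines $M$. Call a vector \emph{used} if it occurs in such a triple.

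For a used vector $x$, let $\xi(x)$ be its projection to the plane orthogonal to the core, and put $R(x)=\la\xi(x),\xi(x)\ra$. Let $B_x$ be the Gram matrix of the core and $x$. Then $R(x)=\det B_x/\det\mathsf C\ne0$. By Theorem \ref{good},
$$N^{-N}\le|R(x)|\le N^C.$$
Give $x$ the angle $\phi(x)$ of the line through $\xi(x)$. This is a circular angle if the plane is definite. Otherwise it is a hyperbolic angle, defined by $\xi(x)=\pm|R(x)|^{1/2}(\cosh\phi,\sinh\phi)$ or the same with the coordinates exchanged. In a triple, the inner products of the projections are at most $N^C$. So the three angles differ by at most $N^2$.

The isometries of $\Lambda$ fixing the core preserve a lattice in the plane. They therefore have a subgroup of index at most $12$ which is trivial, or is generated by a hyperbolic rotation through an angle $\lambda\ge1/2$. In the second case, choose each triple so that its first angle lies in $[0,\lambda)$. Then each orbit contains $O(N^2)$ used vectors.

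\emph{Cells.} Two used vectors $x,x'$ have the same \emph{type} if $R(x)$ and $R(x')$ have the same sign and dyadic size, and their angles lie in the same unit interval. Let $a'$ be the norm of $x'$, and identify $x'$ with its vector of inner products with the basis of $B_x$. For vectors of the same type, $|\la x,x'\ra|\le N^C$. So $x'$ is a column for $B_x$, and its Schur complement satisfies
\begin{equation}\label{square}
|Q|=|R(x')|\,\mathrm{s}(\phi(x)-\phi(x'))^2\le N^C|\phi(x)-\phi(x')|^2,
\end{equation}
where $\mathrm s$ is $\sin$ or $\sinh$. It vanishes only if the angles agree.

If the angles agree, then $x'\in\Lambda\cap\Q\Lambda_{B_x}$. Moreover $\xi(x')=k\xi(x)$ with $|k|\le2$, so $|B_x^{-1}x'|\le N^{C_1}$. Thus the number of used vectors with the type and angle of $x$ is at most $n(x):=n_I$, where $I$ is the subgroup attached to $\Lambda$ and $B_x$.

Split each type according to the dyadic size of this number. We call the resulting sets \emph{cells}. A cell has some number $D$ of distinct angles, each carried by between $n_0$ and $2n_0$ vectors, and $n_0\le n(x)$ on the cell.

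Assign each triple to the largest of its three cells. Given that cell, there are at most $N^C$ choices for the other two. By \eqref{third}, the number of triples assigned to the cell is at most
\begin{equation}\label{triples}
N^C(n_0D)^2\min(n_0D,2^{\alpha N}).
\end{equation}

Suppose that $D\ge8$. Choose a power of two $L$ between $\frac18\min(D,2^{\alpha N})$ and twice that number. Split the unit interval into $L$ equal parts. By Cauchy--Schwarz, at least $D^2/(2L)$ ordered pairs of distinct angles lie in the same part. By \eqref{square}, the cell contains at least $n_0^2D^2/(2L)$ pairs $(x,x')$ with $0<|Q|\le N^C/L^2$. Hence \eqref{triples} is at most
$$N^CL^2\sum_{(x,x')}n(x).$$
If $D<8$, the same bound holds with $L=1$ and no upper bound on $|Q|$. In this case we sum over pairs $(x,x')$ which occur together in an assigned triple, with $x$ in the cell. Each such pair has at most $16n_0$ completions in each other cell.

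\emph{The count.} A pair $(x,x')$ in a family gives a typical matrix $B=B_x$, a column $x'$, a bit $a'$, and a lattice in $\mathcal L(B,x',a')$. These data determine the family, and they determine the pair up to an isometry fixing the core. So they arise $O(N^2)$ times. The number of remaining matrices $M$ is therefore at most
$$N^C\sum_LL^2\sum_{B,t,a'}\ \sum_{x'}1\big(L=1\text{ or }|Q|\le N^C/L^2\big)\,\mu(B,x',a').$$
Here $L\le2^{\alpha N}$ runs over powers of two, $B$ is typical, and $x'$ has last entry $t$. By Theorem \ref{few} and Lemma \ref{ball}, the innermost sum is at most
$$2^m\big(N^CL^{-2}\Sigma(B)+e^{\ep N-cN}+2^{-0.3m}\big).$$
The last two terms are smaller than $L^{-2}$, by the choice of $\alpha$ and $\ep$. There are $N^C$ choices of $L,t,a'$, and $\E\,\Sigma(B)\le N^C$. So the total is at most
$$N^C2^{\binom{m+1}2+m}\le N^C\mathcal N.$$
Dividing by $2^{\binom{N+1}2}=2^N\mathcal N$ completes the proof.
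\end{proof}

\begin{remark}
The gain $L^{-2}$ exactly cancels the loss $L^2$ in the last computation. This is why the polynomial losses, such as the range of $t$ and the number of cells, survive in the final bound. To reach Conjecture \ref{conj} by this method, one would have to reduce their product to $o(N^2)$ for kernel vectors of large support.
\end{remark}

\end{document}
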